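\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cplx}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\gm}{{\mathbf G_m}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\colim}{\operatorname*{colim}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\hq}{/\!\!/}
\newcommand{\Oi}{\Omega^\infty}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
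\newtheorem{corintro}[thmintro]{Corollary}
\newtheorem{questionintro}[thmintro]{Question}
\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}
\numberwithin{equation}{section}
\setlist{noitemsep,topsep=2pt}

\begin{document}
\title{\bf Algebraic vs.\ topological vector bundles:\\ Chern classes and an Oka principle}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compare algebraic vector bundles on a smooth complex affine variety with topological bundles equipped with algebraic representatives of their Chern classes. We prove that the two moduli spaces agree in every rank if and only if they agree stably. For varieties stratified by affine bundles over curves, surfaces or threefolds we obtain three classification theorems, each with an optimal dimension bound. In particular, on a smooth affine quadric the moduli stack of bundles and all polynomial gauge groups have the homotopy types of their topological counterparts.
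\end{abstract}

\section{Introduction}
Let $X$ be a smooth complex affine variety and let $X^{an}$ be the associated complex manifold. Passing to underlying topological bundles gives a map
\[
\mathfrak R_{r,X}:\mathscr V_r(X)\longrightarrow \mathscr V_r^{top}(X)
\]
between sets of isomorphism classes of rank $r$ vector bundles. Let $Q_{2n-1}$ and $Q_{2n}$ be the quadrics $\sum_{i=1}^nx_iy_i=1$ and $\sum_{i=1}^nx_iy_i=z(1-z)$, so that $Q_n^{an}\simeq S^n$. Asok and Fasel proved that $\mathfrak R_{2,Q_{11}}$ is surjective \cite[Theorem 1]{AF17}. We extend their theorem to all ranks, to spaces of bundles, and to varieties that need have no cell structure.

Say that a smooth variety has \emph{width} $\le\delta$ if it has a finite filtration by closed subsets whose successive differences are smooth and $\A^1$-weakly equivalent to smooth varieties of dimension $\le\delta$. Every $Q_n$ has width $\le1$. Write $|\Bun_r(X)|$ for the topological realization of the moduli stack of rank $r$ bundles on $X$. Put $K_r=\prod_{j=1}^rK(\Z(j),2j)$, let $c:BGL_r\to K_r$ be the total Chern class, and consider the induced map
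\[
\gamma_r:\Map(X,BGL_r)\longrightarrow P_r(X):=\Map(X,K_r)\times_{\Map(X^{an},\prod_j K(\Z,2j))}\Map(X^{an},BU(r)).
\]
Mapping spaces out of $X$ are taken in $\A^1$-homotopy theory, so the components of the source form the set $\mathscr V_r(X)$ \cite{AHW}. We call a point of $P_r(X)$ a \emph{marked bundle}. It consists of a topological bundle $E$, algebraic cycles $z_1,\dots,z_r$, and a homology between $z_j$ and $c_j(E)$ for each $j$. A marked bundle is \emph{algebraic} if its component meets the image of $\gamma_r$, and \emph{stably algebraic} if it becomes algebraic after a trivial bundle is added.

\begin{thmintro}\label{thm:width}
Let $X$ be a smooth complex affine variety of width $\le\delta$, and let $r\ge1$.
\begin{enumerate}
\item If $\delta\le1$, then $|\Bun_r(X)|\to\Map(X^{an},BU(r))$ is a weak equivalence. In particular, $\mathfrak R_{r,X}$ is surjective.
\item If $\delta\le2$, then $\gamma_r$ is a weak equivalence. In particular, a topological bundle is algebraizable if and only if its Chern classes are algebraic.
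\item If $\delta\le3$, then $\gamma_r$ is a weak equivalence onto the components of the stably algebraic marked bundles.
\end{enumerate}
Each of the three assertions fails, already for $r=2$, if its bound on $\delta$ is raised by one.
\end{thmintro}

The automorphism group of an algebraic bundle on $X$ is an increasing union of affine varieties, and we give it the inductive limit of their classical topologies.

\begin{corintro}\label{cor:spheres}
For all $n,r\ge1$ the map $\mathfrak R_{r,Q_n}$ is bijective, and for every algebraic bundle $E$ on $Q_n$ the inclusion of $\Aut(E)$ in the group of continuous automorphisms of $E$ is a weak equivalence. For instance, $GL_r(\mathcal O(Q_n))\simeq\Map(S^n,U(r))$.
\end{corintro}

\begin{remintro}\label{rem:examples}
If $\{f=0\}\subset\A^m$ is smooth, then the hypersurface $\sum_{i=1}^nx_iy_i=f(z_1,\dots,z_m)$ has width $\le\max(1,m-1)$. Indeed, the strata $\{x_1=\dots=x_{i-1}=0\ne x_i\}$ have the form $\gm\times\A^k$, and the remaining locus is $\{f=0\}\times\A^n$. These examples include the quadrics, as well as varieties of arbitrarily large dimension whose motives are not Tate. Width is subadditive for products, and a connected reductive group of rank $\delta$ has width $\le\delta$ by the Bruhat decomposition.
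\end{remintro}

\begin{remintro}
Earlier results on quadrics concern small dimensions, ranges accessible by stable methods, or particular homotopy classes; see \cite{AF14a,AF17,AFH20,ABH23,FH,LY} and the survey \cite{ABH26}. Part (2) of Theorem \ref{thm:width} is an unstable relative of the comparison of stable stems in \cite{GI}. For $n=1$, the last assertion of Corollary \ref{cor:spheres} is the theorem of Quillen and Garland--Raghunathan on polynomial loop groups \cite{GR}. Realizations of moduli spaces of bundles underlie the semi-topological K-theory of Friedlander and Walker \cite{FW}, where the stable form of part (1) is studied.
\end{remintro}

Width enters the proofs through the following condition on $X$, which depends on an integer $m\ge0$.
\begin{itemize}[leftmargin=3.2em]
\item[$(\mathrm H_m)$] For every $j$ and every prime $\ell<j$, the cycle map $H^{i,j}(X;\Z/\ell)\to H^i(X^{an};\Z/\ell)$ is bijective for $i<2j-m$ and injective for $i=2j-m$.
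\end{itemize}
The next result applies to every smooth affine variety. In it, $\gamma_\infty=\colim_r\gamma_r$; this map involves only algebraic and topological K-theory and cohomology.

\begin{thmintro}[See Theorems \ref{thm:comparison} and \ref{thm:stable}]\label{thm:general}
Let $X$ be a smooth complex affine variety. The maps $\gamma_r$ are weak equivalences for all $r$ if and only if $\gamma_\infty$ is a weak equivalence. For this, $(\mathrm H_0)$ is sufficient and $(\mathrm H_1)$ is necessary. If the maps $CH^j(X)\to H^{2j}(X^{an};\Z)$ have torsion-free cokernels, then $(\mathrm H_0)$ is necessary as well.
\end{thmintro}

Condition $(\mathrm H_0)$ is automatic for threefolds, where one recovers the classification by Chern classes of \cite{KM,AF14b}. It can fail for fourfolds, as the examples of \cite{AFH19} show. We also prove that the Oka principle of Theorem \ref{thm:width}(1) holds on any smooth affine $X$ on which it holds for algebraic cycles (Theorem \ref{thm:oka}). For this principle we do not obtain a necessary and sufficient condition.

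\begin{questionintro}
If $|\Bun_r(X)|\to\Map(X^{an},BU(r))$ becomes a weak equivalence in the colimit over $r$, is it a weak equivalence for each $r$?
\end{questionintro}

The idea of studying algebraizability through the unstable Adams--Novikov resolution is due to Asok, Fasel and Hopkins. It rests on Hopkins' Wilson space hypothesis; see the introductions of \cite{HH,BEH}. Section \ref{s:loops} derives the case of that hypothesis which we need from \cite{Voe10,EHK,BEH}. In Section \ref{s:chern} we resolve the total Chern class, using a convergence theorem of Bachmann, Engelmann and Mattis \cite{BEM}, and prove Theorem \ref{thm:general}. Section \ref{s:families} treats families of bundles and contains the proofs of Theorem \ref{thm:width} and Corollary \ref{cor:spheres}.

\subsubsection*{Notation/Preliminaries}
We work over $\cplx$ and in $\infty$-categories. A motivic space is an $\A^1$-invariant Nisnevich sheaf on smooth schemes of finite type. We write $\map$ for mapping spectra and $Z\hq G$ for homotopy orbits. A map is $n$-truncated if its fibers are; for $n=-1$ this means an inclusion of components, and for $n=-2$ an equivalence.

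The realization $|-|$ is the colimit-preserving extension of $U\mapsto U^{an}$ to presheaves and to motivic spectra. It preserves finite products, inverts motivic equivalences and \'etale-local weak equivalences \cite{DI}, and sends locally $n$-connected maps to $n$-connected maps.

Motives are $H\Z$-modules, and $M(Z)$ and $\widetilde M(Z)$ are the motive and reduced motive of $Z$. We put $E\{q\}=\Sigma^{2q,q}E$. The slice filtration is denoted by $f_q$, its layers by $s_q$, and $E/f_q$ stands for $E/f_qE$. Connectivity refers to the homotopy $t$-structure. We use the following facts freely.
\begin{itemize}
\item The functor $f_q$ preserves colimits and $n$-connective objects \cite[Proposition 4]{Bac}. If $E$ is $n$-connective and $U$ is smooth, then $\map(U_+,E)$ is $(n-\dim U)$-connective. If $E$ is also $q$-effective, then $|E|$ is $(n+q)$-connective.
\item One has $s_q\MGL=H(\pi_{2q}MU)\{q\}$ and $s_q\KGL=H\Z\{q\}$, and $f_q\MGL$ and $f_q\KGL$ are $q$-connective. The summand $\mathrm{BP}$ of $\MGL_{(\ell)}$ has slices $H(\pi_{2q}BP)\{q\}$ \cite{Hoy,Spi,Lev}.
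\item If $U$ is smooth, then $H^{i,j}(U;A)=0$ for $i>2j$.
\end{itemize}
The fiber $f_1\MGL$ of $\MGL\to H\Z$ is $1$-connective and $1$-effective. Hence $H\Z\otimes_{\MGL}-$ is conservative on connective modules, and it does not change the first nonzero slice of an effective module.

\section{Some infinite loop spaces}\label{s:loops}
This section describes the motives and realizations of the spaces from which $BGL_r$ will be assembled. For the spaces of algebraic cobordism, Voevodsky's computations bound the degrees of the Tate summands from below, and smoothness of Hilbert schemes bounds them from above.

\subsection{Even spectra}
Call a connective effective motive $N$ \emph{proper through weight $n$} if, for $0\le q\le n$, the motive $f_qN$ is $q$-connective and $s_qN\simeq C_q(N)\otimes\Z\{q\}$ for a connective complex $C_q(N)$ of abelian groups. Call it \emph{proper} if this holds for all $n$. The functor $C\mapsto C\otimes\Z\{q\}$ is fully faithful, so $C_q$ is functorial and these classes are closed under colimits and extensions. We abbreviate $C_q(M(Z))$ to $C_q(Z)$.

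If $N$ is proper through weight $n-1$ and $N'$ is proper and $1$-effective, then $N\otimes N'$ is proper through weight $n$; to see this, filter $N'$ by $s_1N',\dots,s_nN'$ and $f_{n+1}N'$. For proper motives, $C_q(N\otimes N')=\bigoplus_{a+b=q}C_a(N)\otimes C_b(N')$.

If $N$ is proper, then $|f_qN|$ is $2q$-connective and $|s_qN|=C_q(N)[2q]$. Thus, if $R$ is $\Z$ or a field and $C_q(N)\otimes R$ lies in degree $0$ for all $q\le n$, there are natural isomorphisms
\begin{equation}\label{eq:betti}
C_q(N)\otimes R\cong H_{2q}(|N|\otimes R)\qquad(q\le n).
\end{equation}

We need the following results of Voevodsky \cite[\S3]{Voe10} about $K=K(\Z(q),2q)$ for $q\ge1$. The realization of $K$ is $K(\Z,2q)$. The motive $\widetilde M(K)$ is a direct sum of compact motives, namely the symmetric powers of $\Z\{q\}$. With coefficients in a prime field $\F$, it is a direct sum of motives $\F\{a\}[i]$ with $a\ge q$ and $i\ge0$.

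\begin{lem}\label{lem:EM}
The motive $\widetilde M(K)$ is proper and $q$-effective. If the integer $m$ is invertible in $\F$, then multiplication by $m$ on $K$ induces an equivalence on each $C_a(K)\otimes\F$.
\end{lem}
\begin{proof}
Let $N$ be one of the compact summands. The coreflection onto the localizing subcategory generated by the $\Z\{a\}$, $a\ge q$, preserves colimits. Its counit at $N$ is an equivalence with coefficients in every prime field, hence integrally. Being compact, $N$ then lies in the thick subcategory generated by these objects. So its slice filtration is finite and each $C_a(N)$ is perfect. These complexes are connective because they are so over every prime field.

The splitting over $\F$ shows that $\bigoplus_aH_{b-2a}(C_a(K)\otimes\F)$ is the associated graded of a natural finite filtration on $H_b(K(\Z,2q);\F)$. Multiplication by $m$ induces an automorphism of this finite-dimensional vector space, and therefore of each graded piece.
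\end{proof}

Call a motivic spectrum $E$ \emph{even} if it is $1$-effective, each $f_qE$ is $q$-connective, and $s_qE\simeq HA_q\{q\}$ for torsion-free groups $A_q=A_q(E)$. For $n\ge1$, the spectra $\MGL\{n\}$, $H\Z\{n\}$ and $f_n\KGL$ are even.

\begin{prop}\label{prop:even}
Let $E$ be even.
\begin{enumerate}
\item The motive $M(\Oi E)$ is proper, and $C_q(\Oi E)\simeq C_q(\Oi(E/f_{n+1}))$ for $q\le n$.
\item The natural map $|\Oi E|\to\Oi|E|$ is an equivalence.
\item Let $E\to E'$ be a map of even spectra and let $\F$ be a prime field. Suppose that, for each $q\le n$, the group $A_q(E)$ is finitely generated and $A_q(E')$ is obtained from it by inverting primes that are invertible in $\F$. Then $C_q(\Oi E)\otimes\F\simeq C_q(\Oi E')\otimes\F$ for $q\le n$.
\end{enumerate}
\end{prop}
\begin{proof}
Put $Z_n=\Oi(E/f_{n+1})$ and $\Gamma=K(A_n(n),2n)$. These spaces are connected, so $Z_{n-1}=Z_n\hq\Gamma$. The space $\Gamma$ is a filtered colimit of finite powers of $K(\Z(n),2n)$, so $\widetilde M(\Gamma)$ is proper and $n$-effective. The skeleta of the bar construction give the fiber of $M(Z_n)\to M(Z_{n-1})$ an exhaustive increasing filtration with quotients
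\begin{equation}\label{eq:bar}
M(Z_n)\otimes\widetilde M(\Gamma)^{\otimes s}[s-1],\qquad s\ge1.
\end{equation}
In particular, the fiber is $n$-effective. Assume that $M(Z_{n-1})$ is proper. If $M(Z_n)$ is proper through weight $q-1$, then the motives \eqref{eq:bar} are proper through weight $q$, and hence so is $M(Z_n)$. By double induction, every $M(Z_n)$ is proper.

The fiber of $M(\Oi E)\to M(Z_n)$ is $(n+1)$-connective, while $s_qM(Z_n)$ is independent of $n\ge q$. Letting $n$ grow proves (1).

Assertion (2) holds for the slices of $E$. Since $|Z_{n-1}|=|Z_n|\hq|\Gamma|$, it follows for each $E/f_{n+1}$ by comparing fiber sequences, and then for $E$ by connectivity.

In (3), the map $\Gamma\to\Gamma'$ at each stage up to $n$ is the map to a telescope of multiplications, so Lemma \ref{lem:EM} applies to it. The same double induction, using \eqref{eq:bar}, gives the result.
\end{proof}

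\subsection{The spaces of algebraic cobordism}
Call a pointed motivic space $Z$ \emph{pure} if $\widetilde M(Z)$ is proper and $1$-effective and each $C_q(Z)$ is a finitely generated free group in degree $0$. The space $BSL_r$ is pure. Call an $\MGL$-module \emph{free} if it has the form $\bigoplus_{q\ge1}\MGL\{q\}^{b_q}$ with all $b_q$ finite. Such a module is even, and by connectivity the sum is also a product.

\begin{lem}\label{lem:free}
If $Z$ is pure, then $\MGL\wedge Z$ is free. If $\gm$ acts on the pointed space $Z$, then $\MGL\wedge Z$ is equivariantly equivalent to a free module with trivial action.
\end{lem}
\begin{proof}
Since $\operatorname{Hom}(\Z\{a\},\Z\{b\}[i])=0$ for $i>0$, the motive $\widetilde M(Z)/f_{q+1}$ is the sum of its slices. Consequently $H^{i,j}(Z)=0$ for $i>2j$, and there is a class in $\widetilde H^{2q,q}(Z;C_q(Z))$ that induces the identity on $s_q$. It lifts along the slice tower of $\MGL$, because the obstructions lie in groups $H^{2j+1,j}$. The lifts define a map
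\[
\phi:\MGL\wedge Z\longrightarrow\prod_{q\ge1}C_q(Z)\otimes\MGL\{q\}.
\]
After applying $H\Z\otimes_{\MGL}-$, it becomes a map of proper motives that is an equivalence on slices, and hence an equivalence. Thus $\phi$ is an equivalence.

In the equivariant case, consider the Gysin sequence
\[
H^{i-2,j-1}(Z\hq\gm)\to H^{i,j}(Z\hq\gm)\to H^{i,j}(Z)\to H^{i-1,j-1}(Z\hq\gm).
\]
By induction on $j$, the group $H^{i,j}(Z\hq\gm)$ vanishes for $i>2j$ and maps onto $H^{i,j}(Z)$ for $i=2j$. The same is true relative to the section $B\gm$. We can therefore choose the classes and their lifts on $(Z\hq\gm)/B\gm$, which makes $\phi$ equivariant.
\end{proof}

\begin{prop}\label{prop:wilson}
If $E$ is a free $\MGL$-module, then $\Oi E$ is pure.
\end{prop}
\begin{proof}
By Proposition \ref{prop:even}(1) and the K\"unneth formula, it suffices to treat $W=\Oi\MGL\{n\}$. This space is a retract of $\Oi(\MGL\wedge\mathbb P^n_+)$.

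Let $h(U)$ be the groupoid of finite syntomic $U$-schemes equipped with a map to $\mathbb P^n$. By \cite[\S4.1]{EHK}, the space $\Oi(\MGL\wedge\mathbb P^n_+)$ is the motivic localization of the group completion of $h$. Let $h_d$ be the part of degree $d$, and form $h_\infty=\colim_dh_d$ by adding a fixed point. For $n=0$, \cite[Proposition 4.1]{BEH} says that $h_\infty$ is $\A^1$-connected. The same follows for all $n$: connectedness can be tested on fields, and over an infinite field a finite subscheme of $\mathbb P^n$ lies in an affine chart. The group completion theorem \cite[\S3]{BEH} now identifies the motive of $\Oi(\MGL\wedge\mathbb P^n_+)$ with $M(\Z\times h_\infty)$.

Choosing an embedding in $\A^\infty$ does not change the motivic homotopy type \cite[Lemma 3.5.1]{EHK}. So $h_d$ is equivalent to $\colim_mH_{d,m}$, where $H_{d,m}$ parametrizes the local complete intersections of length $d$ in $\A^m\times\mathbb P^n$ that embed in $\A^m$ under the projection. These subschemes are unobstructed, so $H_{d,m}$ is smooth. Thus $M(W)$ is a summand of $\colim_d\colim_mM(H_{d,m})$.

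Let $\F$ be a prime field. We show by induction on $q$ that $C_q(W)\otimes\F$ lies in degree $0$. By the inductive hypothesis and the connectivity of $C_q(W)$, the motive $M(W;\F)/f_{q+1}$ is the sum of its slices. If $H_i(C_q(W)\otimes\F)\ne0$, it therefore has $\F\{q\}[i]$ as a summand. By compactness, so does some $M(H_{d,m};\F)/f_{q+1}$. Then $H^{2q+i,q}(H_{d,m};\F)\ne0$, which forces $i=0$.

It follows that the connective complex $C_q(W)$ is a torsion-free group in degree $0$. By \eqref{eq:betti} and Proposition \ref{prop:even}(2), it equals $H_{2q}(\Oi\Sigma^{2n}MU;\Z)$, which is finitely generated.
\end{proof}

\section{Some results on Chern classes and algebraizability}\label{s:chern}
The total Chern class is a rational equivalence, and in weight $j$ it fails to be an equivalence only at primes $\ell<j$. We make this precise by means of a cosimplicial resolution, and then compare maps out of $X$ and out of $X^{an}$ term by term.

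\subsection{Resolving the total Chern class}
For an effective $\MGL$-module $E$, put $\Theta E=\bigoplus_\ell(f_{\ell+1}E)/\ell^\infty$, where $\ell$ runs over the primes. Let $\Lambda E$ be the cofiber of the natural map $\Sigma^{-1}\Theta E\to E$. Then $\Lambda E/\ell=(E/f_{\ell+1})/\ell$. It follows that $\Lambda$ is the localization whose kernel is the tensor ideal of modules $N$ such that $N\otimes\Q=0$ and $N/\ell$ is $(\ell+1)$-effective for every $\ell$. We have $s_q\Lambda E=s_qE[1/(q-1)!]$, and $\Lambda$ preserves even modules. Write
\[
\lambda_E:\Oi E\longrightarrow\Oi\Lambda E.
\]
A pointed map is a \emph{$\Lambda$-equivalence} if $\Lambda(\MGL\wedge-)$ inverts it.

We have $K_r=B\gm\times K'_r$, where $K'_r=\Oi\bigoplus_{j=2}^rH\Z\{j\}$. Let $K_r\to L_r$ and $K'_r\to L'_r$ be the corresponding maps $\lambda$, so that $L_r=B\gm\times L_r'$. We represent $c_j$ by a map out of $BGL/BGL_{j-1}$; this makes the maps $c:BGL_r\to K_r$ compatible as $r$ varies.

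\begin{lem}\label{lem:lambda}
The map $\lambda_E$ is a $\Lambda$-equivalence if $E$ is even and all $A_q(E)$ are finitely generated. The map $BSL_r\to K'_r$ is also a $\Lambda$-equivalence.
\end{lem}
\begin{proof}
All the spaces involved have proper motives. By the description of the kernel of $\Lambda$ and the properties of $H\Z\otimes_{\MGL}-$, it suffices to obtain equivalences on $C_q\otimes\F$ whenever $\ell$ is prime, $q\le\ell$, and $\F$ is $\Q$ or $\F_\ell$. For $\lambda_E$ this is Proposition \ref{prop:even}(3).

The spectrum $\mathrm{BP}$ has no slices in weights $1,\dots,\ell-2$. Hence $H\Z_{(\ell)}\{j\}$ is a retract of $\MGL_{(\ell)}\{j\}/f_{j+\ell-1}$. For $j\ge2$ and $q\le\ell$, Proposition \ref{prop:even}(3) then makes $C_q(K(\Z(j),2j))\otimes\F$ a retract of $C_q(\Oi\MGL\{j\})\otimes\F$, which lies in degree $0$. By \eqref{eq:betti}, we are reduced to showing that $BSU(r)\to\prod_{j=2}^rK(\Z,2j)$ is an $\F$-homology isomorphism in degrees $\le2\ell$. This holds because $H^*(K(\Z,2j);\F)$ is polynomial on the fundamental class below degree $2j+2\ell-2$.
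\end{proof}

Let $\mathsf T$ be the monad $Z\mapsto\Oi(\MGL\wedge Z)$ on pointed motivic spaces. Bachmann, Engelmann and Mattis prove that, over an algebraically closed field, $Z\simeq\Tot\mathsf T^{\bullet+1}Z$ for every connected, nilpotent, $2$-effective motivic space $Z$ \cite{BEM}.\footnote{The unpointed monad $\mathsf T_+Z=\Oi(\MGL\wedge Z_+)$ gives the same totalization. Indeed, $\mathsf TZ$ is a $\mathsf T_+$-algebra and $\mathsf T_+Z=\mathsf TZ\times\Oi\MGL$, so the augmented rows and columns of $\mathsf T_+^{\bullet+1}\mathsf T^{\bullet+1}Z$ are split.} This applies to $BSL_r$: it is $\A^1$-simply connected, and the quotients $BSL_i/BSL_{i-1}$ are Thom spaces of bundles of rank $i\ge2$. The analogous statement for $MU$ and simply connected topological spaces is classical \cite{BCM}.

\begin{prop}\label{prop:resolution}
Let $g_r$ be the composite $BGL_r\to K_r\to L_r$. There are cosimplicial arrows $g_r^\bullet$ under $g_r$, natural in $r$, with the following properties.
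\begin{enumerate}
\item One has $g_r\simeq\Tot g_r^\bullet$ and $|g_r|\simeq\Tot|g_r^\bullet|$.
\item Each $g_r^s$ is equivalent to $\lambda_E$ for an even module $E$.
\item For $r\le r'$ and each $s$, there is a fiber sequence of arrows $g_r^s\to g_{r'}^s\to\lambda_{E''}$, with $E''$ even, which remains a fiber sequence after realization.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\gm$ act on $SL_r$ by conjugation with $\operatorname{diag}(t,1,\dots,1)$, so that $BGL_r=BSL_r\hq\gm$. The classes $c_j$ with $j\ge2$ are trivialized on $BGL_1$. They give an equivariant pointed map $BSL_r\to L'_r$, where the target has trivial action.

Let $\mathsf T_\Lambda$ be the monad $\Oi\Lambda(\MGL\wedge-)$. The monads $\mathsf T$ and $\mathsf T_\Lambda$ come from symmetric monoidal left adjoints, so they and the morphism $\mathsf T\to\mathsf T_\Lambda$ lift to pointed $\gm$-spaces. Define
\[
g_r^\bullet:(\mathsf T^{\bullet+1}BSL_r)\hq\gm\longrightarrow(\mathsf T_\Lambda^{\bullet+1}L'_r)\hq\gm.
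\]

By Lemma \ref{lem:free}, Proposition \ref{prop:wilson} and induction, $\mathsf T^sBSL_r$ is pure and $E_r^s=\MGL\wedge\mathsf T^sBSL_r$ is free with trivial action. Suppose that $\mathsf T^sBSL_r\to\mathsf T^s_\Lambda L'_r$ is a $\Lambda$-equivalence, as it is for $s=0$ by Lemma \ref{lem:lambda}. The map for $s+1$ is then equivariantly identified with $\lambda_{E^s_r}$, which is again a $\Lambda$-equivalence. This proves (2), with $E=H\Z\{1\}\oplus E_r^s$.

Assertion (1) can be checked on fibers over $B\gm$ and $BU(1)$. The target resolution is split, since $L'_r$ is a $\mathsf T_\Lambda$-algebra. The source resolution converges by \cite{BEM}. By Proposition \ref{prop:even}(2), its realization is the $MU$-resolution of $BSU(r)$, which also converges.

For (3), we claim that $E_r^s\to E^s_{r'}$ has a retraction once actions are forgotten. For $s=0$, the equivalence $\phi$ of Lemma \ref{lem:free} can be built from monomials in the Chern classes, and these extend to $BSL_{r'}$. Applying $\MGL\wedge\Oi(-)$ passes from $s$ to $s+1$. Hence the cofiber of $\mathsf T^sBSL_r\to\mathsf T^sBSL_{r'}$ is pure, and $E''=E^s_{r'}/E^s_r$ is free with trivial action by Lemma \ref{lem:free}. Now apply $\Oi$ and $\Oi\Lambda$ to the equivariant fiber sequence $E_r^s\to E^s_{r'}\to E''$, and take orbits of the first two terms. The assertion about realizations follows from Proposition \ref{prop:even}(2).
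\end{proof}

\subsection{Lifting marked bundles from topology}
Fix a smooth variety $X$. For a motivic space $Y$, put $\Alg(Y)=\Map(X,Y)$ and $\Top(Y)=\Map(X^{an},|Y|)$. Each map $g:Y\to Y'$ gives a map
\[
\gamma(g):\Alg(Y)\longrightarrow P(g):=\Alg(Y')\times_{\Top(Y')}\Top(Y),
\]
and $\gamma_r=\gamma(c)$. For a motivic spectrum $E$, let $D(E)$ be the fiber of $\map(X_+,E)\to\map(X^{an}_+,|E|)$. The functor $D$ preserves colimits. Write $D_j=D_j(X)=D(H\Z\{j\})$. Condition $(\mathrm H_m)$ then says that
\begin{equation}\label{eq:H}
\pi_k(D_j/\ell)=0\quad\text{for all }k\ge m\text{ and all primes }\ell<j.
\end{equation}

\begin{lem}\label{lem:term}
If $X$ satisfies $(\mathrm H_m)$ and $E$ is an even module, then $\gamma(\lambda_E)$ is $(m-2)$-truncated.
\end{lem}
\begin{proof}
By Proposition \ref{prop:even}(2), the map $\gamma(\lambda_E)$ is obtained by applying $\Oi$ to a map of spectra with cofiber $D(\Theta E)$. We must show that $\pi_kD(\Theta E)=0$ for $k\ge m$. We have $s_j\Theta E=HB\{j\}$, where $B$ is a torsion group involving only primes $\ell<j$. Writing $B$ as a union of finite groups, we see from \eqref{eq:H} that $\pi_kD(s_j\Theta E)=0$ for $k\ge m$. The lemma follows, since the connectivity of $D(f_n\Theta E)$ tends to infinity with $n$.
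\end{proof}

\begin{thm}\label{thm:comparison}
If $X$ satisfies $(\mathrm H_m)$, then every $\gamma_r$ is $(m-2)$-truncated. If $X$ satisfies $(\mathrm H_1)$, then every stably algebraic marked bundle is algebraic.
\end{thm}
\begin{proof}
Proposition \ref{prop:resolution} gives $\gamma(g_r)=\Tot\gamma(g_r^\bullet)$, so this map is $(m-2)$-truncated by Lemma \ref{lem:term}. It factors as
\begin{equation}\label{eq:factor}
\Alg(BGL_r)\xrightarrow{\ \gamma_r\ }P_r(X)\longrightarrow P(g_r).
\end{equation}
The second map is a base change of $\gamma(K_r\to L_r)$, so it is $(m-2)$-truncated too. Hence so is $\gamma_r$.

Now let $m=1$ and $r\le r'$. Proposition \ref{prop:resolution}(3) gives a map of fiber sequences
\[
\begin{array}{ccccc}
\Alg(Y_r^s)&\longrightarrow&\Alg(Y_{r'}^s)&\longrightarrow&\Alg(\Oi E'')\\
\downarrow&&\downarrow&&\downarrow\\
P(g_r^s)&\longrightarrow&P(g_{r'}^s)&\longrightarrow&P(\lambda_{E''}),
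\end{array}
\]
where $Y^s_r$ is the source of $g_r^s$. The right vertical map is an inclusion of components, so the left square is cartesian. Totalizing the left squares gives
\[
\Alg(BGL_r)\simeq\Alg(BGL_{r'})\times_{P(g_{r'})}P(g_r).
\]
Thus, if a point of $P_r(X)$ becomes algebraic in rank $r'$, its image in $P(g_r)$ comes from $\Alg(BGL_r)$. Since the second map in \eqref{eq:factor} is an inclusion of components, the point itself is algebraic.
\end{proof}

\subsection{From K-theory to finite rank}
The converse rests on the factor $(q-1)!$ by which the Chern class $c_q$ differs from the projection of K-theory to its $q$-th slice.

\begin{thm}\label{thm:stable}
Suppose that $\gamma_\infty$ is an equivalence. Then $X$ satisfies $(\mathrm H_1)$, and every $\gamma_r$ is an equivalence. If, in addition, the maps $CH^j(X)\to H^{2j}(X^{an};\Z)$ have torsion-free cokernels, then $X$ satisfies $(\mathrm H_0)$.
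\end{thm}
\begin{proof}
Put $F_q=f_q\KGL$, so that $BGL=\Oi F_1$. For $k\ge0$, consider the functor sending a pointed space $Y$ to $\pi_k$ of the fiber of $\Alg(Y)\to\Top(Y)$ over the constant map. It preserves finite products, and it sends $\Oi E$ to $\pi_kD(E)$ when $E$ is even. We obtain cup products on $\bigoplus_j\pi_kD_j$ and Chern classes $c_j:\pi_kD(F_1)\to\pi_kD_j$ satisfying the Whitney formula. The hypothesis implies that
\[
c:\pi_kD(F_1)\longrightarrow1+\bigoplus_{j\ge1}\pi_kD_j
\]
is bijective.

By Proposition \ref{prop:even}, the motive $\widetilde M(\Oi F_q)$ is proper and $q$-effective. So $c_j$ vanishes on $\Oi F_q$ for $j<q$, and $c_q$ is determined by its realization. Bott's integrality theorem then gives, for $\xi\in\pi_kD(F_q)$ with image $\bar\xi\in\pi_kD_q$,
\begin{equation}\label{eq:bott}
c_j(\xi)=0\quad(j<q),\qquad c_q(\xi)=\pm(q-1)!\,\bar\xi.
\end{equation}

We prove by induction on $q$ that, for all $k\ge0$, multiplication by $a=(q-1)!$ is bijective on $\pi_kD_q$ and $\pi_kD(F_q)\to\pi_kD_q$ is surjective. The inductive hypothesis and \eqref{eq:bott} identify $\pi_kD(F_q)$ with the subgroup of $\pi_kD(F_1)$ on which $c_1,\dots,c_{q-1}$ vanish. Given $x\in\pi_kD_q$, choose $\xi$ with $c(\xi)=1+x$. Then $\xi$ lies in this subgroup and $x=\pm a\bar\xi$, so multiplication by $a$ is surjective. If $ax=0$, then $x^2=\pm(ax)\bar\xi=0$, and so $c(a\xi)=(1+x)^a=1$. This gives $a\xi=0$, and hence $x=0$. Finally, taking $x=\pm ay$ shows that any $y\in\pi_kD_q$ has the form $\bar\xi$. This completes the induction.

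For $\ell<j$, it follows that $\pi_k(D_j/\ell)=0$ for $k\ge1$, and that $\pi_0(D_j/\ell)$ is the $\ell$-torsion of $\pi_{-1}D_j$. The latter group is the cokernel of $CH^j(X)\to H^{2j}(X^{an};\Z)$. This proves the assertions about $(\mathrm H_1)$ and $(\mathrm H_0)$. Every marked bundle is stably algebraic by hypothesis, so Theorem \ref{thm:comparison} shows that every $\gamma_r$ is an equivalence.
\end{proof}

Theorem \ref{thm:general} follows from Theorems \ref{thm:comparison} and \ref{thm:stable}, because a colimit of equivalences is an equivalence.

\section{Families of vector bundles}\label{s:families}
We now let bundles vary over a smooth parameter scheme $U$. Rigidity makes the fibers of the total Chern class locally constant in the \'etale topology, which allows us to pass to realizations.

\subsection{An Oka principle}
Let $X$ be smooth and affine. An underline denotes the presheaf obtained by replacing $X$ with $X\times U$; thus $\underline\Alg(Y)(U)=\Map(X\times U,Y)$. Realization induces maps $|\underline\Alg(Y)|\to\Top(Y)$.

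The presheaf $\Bun_r(X)$ sends $U$ to the groupoid of rank $r$ bundles on $X\times U$. By affine representability \cite[\S5]{AHW}, its singular construction agrees with $\underline\Alg(BGL_r)$ on affine $U$. Hence $|\Bun_r(X)|\simeq|\underline\Alg(BGL_r)|$.

For a closed point $u\in U$, the stalk $\mathcal F_u$ of a presheaf $\mathcal F$ is its colimit over the \'etale neighborhoods $V$ of $u$. These stalks detect \'etale-local equivalences. The rigidity theorem \cite[Theorem 4.4]{SV} says that $\mathcal F_u\cong\mathcal F(u)$ if $\mathcal F$ is a homotopy invariant presheaf with transfers that is killed by a positive integer. It applies to the motivic and the singular cohomology of $X\times U$ with finite coefficients.

\begin{prop}\label{prop:families}
If $X$ satisfies $(\mathrm H_0)$, then the following squares are cartesian, the second for every closed point $u$ of every smooth $U$:
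\[
\begin{array}{ccc}
|\Bun_r(X)|&\longrightarrow&\Top(BGL_r)\\
\downarrow&&\downarrow\\
|\underline\Alg(K_r)|&\longrightarrow&\Top(K_r),
\end{array}
\qquad\qquad
\begin{array}{ccc}
\underline\Alg(BGL_r)_u&\longrightarrow&\Alg(BGL_r)\\
\downarrow&&\downarrow\\
\underline\Alg(K_r)_u&\longrightarrow&\Alg(K_r).
\end{array}
\]
\end{prop}
\begin{proof}
We first show that $\underline\gamma_r:\underline\Alg(BGL_r)\to\underline P_r$ is an equivalence on stalks. The varieties $X\times V$ all have the same dimension $e$. The connectivity estimate in the proof of Lemma \ref{lem:term} is therefore uniform in $V$. That proof, combined with rigidity, shows that $\underline\gamma(\lambda_E)$ is an equivalence on stalks for every even module $E$.

Fix a section of $\underline P(g_r)$ near $u$. Over each $V$, the fiber of $\gamma(g_r)$ at this section is the totalization of the fibers of the maps $\gamma(g_r^s)$. These fibers are $e$-truncated, because $X\times V$ satisfies $(\mathrm H_e)$ by Lemma \ref{lem:width} below. On $e$-truncated spaces totalization is a finite limit, so it commutes with the colimit over $V$. Hence $\underline\gamma(g_r)$ is an equivalence on stalks, and by \eqref{eq:factor} so is $\underline\gamma_r$.

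It remains to prove the proposition with $\underline P_r$ in place of $\underline\Alg(BGL_r)$. The map $BU(r)\to|K_r|$ is a rational equivalence of simply connected spaces of finite type. Its Moore--Postnikov tower thus starts with $B_0=|K_r|$ and consists of fiber sequences $B_m\to B_{m-1}\to K(\Pi_m,m+1)$ with $\Pi_m$ finite. Define $\mathcal P_m$ like $\underline P_r$, but with $B_m$ in place of $BU(r)$. Then $\mathcal P_0=\underline\Alg(K_r)$, and there are fiber sequences
\[
\mathcal P_m\longrightarrow\mathcal P_{m-1}\longrightarrow\mathcal K,\qquad
\mathcal K(U)=\Map(U^{an},\kappa),\qquad\kappa=\Map(X^{an},K(\Pi_m,m+1)).
\]
By rigidity, $\mathcal K$ is \'etale-locally equivalent to the constant presheaf $\kappa$. A sheaf $\mathcal F$ over the constant sheaf $\kappa$ is the colimit over $x\in\kappa$ of its fibers $\mathcal F_x$. So the fibers of $|\mathcal F|\to\kappa$ are the spaces $|\mathcal F_x|$. Induction on $m$ now gives
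\[
|\mathcal P_m|\simeq|\mathcal P_0|\times_{\Top(K_r)}\Map(X^{an},B_m),\qquad
(\mathcal P_m)_u\simeq(\mathcal P_0)_u\times_{\mathcal P_0(u)}\mathcal P_m(u).
\]

The connectivity of $(\underline P_r)_u\to(\mathcal P_m)_u$ tends to infinity with $m$, since $e$ is fixed. The second formula then shows that this connectivity is at least $m-2\dim X$, independently of $U$. The same bound holds for $|\underline P_r|\to|\mathcal P_m|$. Letting $m$ tend to infinity finishes the proof.
\end{proof}

For any smooth variety $X$, let $S_j(X)$ be the realization of the presheaf of connective spectra $U\mapsto\map((X\times U)_+,H\Z\{j\})$. Since realization preserves colimits and finite products, $\Oi S_j(X)=|\underline\Alg(K(\Z(j),2j))|$. This is the space of codimension $j$ cycles, whose homotopy groups are the morphic cohomology groups of $X$; see \cite{FW}. We say that \emph{the Oka principle holds for cycles} on $X$ if $\Oi S_j(X)\to\Map(X^{an},K(\Z,2j))$ is an equivalence for all $j\ge1$. Equivalently, the fiber $D'_j(X)$ of $S_j(X)\to\map(X^{an}_+,\Sigma^{2j}H\Z)$ satisfies
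\begin{equation}\label{eq:oka}
\pi_kD'_j(X)=0\quad\text{for }k\ge-1.
\end{equation}
For $j\le0$ this vanishing is automatic.

\begin{thm}\label{thm:oka}
Let $X$ be a smooth affine variety on which the Oka principle holds for cycles. Then $|\Bun_r(X)|\to\Map(X^{an},BU(r))$ is a weak equivalence for every $r$.
\end{thm}
\begin{proof}
By rigidity, $\map(X_+,H\Z\{j\})\to S_j(X)$ is an equivalence modulo every prime $\ell$. Thus $D_j/\ell\simeq D'_j/\ell$, and \eqref{eq:oka} implies $(\mathrm H_0)$. The bottom map in the first square of Proposition \ref{prop:families} is an equivalence by hypothesis, so the top map is one too.
\end{proof}

\subsection{Varieties of small width}
The spectra $D_j(X)$ and $D_j'(X)$ are exact functors of $M(X)$. For a smooth closed subvariety $Z\subset X$ of codimension $a$, the Gysin triangle therefore gives a fiber sequence
\begin{equation}\label{eq:gysin}
D_{j-a}(Z)\longrightarrow D_j(X)\longrightarrow D_j(X\setminus Z),
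\end{equation}
and similarly for $D'$. So a vanishing range that holds in all weights for all strata also holds for $X$.

\begin{lem}\label{lem:width}
A smooth variety of width $\le\delta$ satisfies $(\mathrm H_m)$ for all $m\ge\max(0,\delta-2)$. If $\delta\le1$, the Oka principle holds for cycles on it.
\end{lem}
\begin{proof}
Let $S$ be smooth of dimension $\le\delta$. The Beilinson--Lichtenbaum theorem \cite{Voe11} says that $H^{i,j}(S;\Z/\ell)\to H^i(S^{an};\Z/\ell)$ is bijective for $i\le j$, injective for $i=j+1$, and bijective for all $i$ when $j\ge\dim S$. Hence $D_j(S)/\ell=0$ for $j\ge\delta$, while for $j<\delta$ its homotopy groups vanish in degrees $k\ge j-1$. In every weight they therefore vanish for $k\ge\delta-2$. The first assertion follows from \eqref{eq:gysin}.

For the second, \eqref{eq:gysin} reduces us to proving $D'_j(S)=0$ when $j\ge1$ and $S$ is a point or a smooth projective curve. This is a case of Friedlander--Lawson duality (see \cite{FW}), whose proof we recall. The presheaf defining $S_j(S)$ is represented by $M(S)^\vee\{j\}$, which is a summand of $M(V)$ for $V=S\times\mathbb P^j$. By \cite[Theorem 6.8]{SV}, the presheaf represented by $M(V)$ realizes to the group completion of $\coprod_d\operatorname{Sym}^dV^{an}$. The Dold--Thom theorem identifies this with $H\Z\wedge V^{an}_+=|M(V)|$, as required.
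\end{proof}

Assertions (1)--(3) of Theorem \ref{thm:width} now follow from Lemma \ref{lem:width} and Theorems \ref{thm:oka} and \ref{thm:comparison}.

\begin{proof}[Proof of Corollary \ref{cor:spheres}]
Let $X=Q_n$. We have $M(Q_n)=\Z\oplus\Z(\lceil n/2\rceil)[n]$. So $CH^j(Q_n\times V)$ equals $CH^j(V)$ for odd $n$, and $CH^j(V)\oplus CH^{j-n/2}(V)$ for even $n$. It follows that $\underline\Alg(K_r)_u\to\Alg(K_r)$ is bijective on components. This map has a section, so its fibers are connected. By the second square of Proposition \ref{prop:families}, every family of bundles on $Q_n$ is therefore \'etale-locally constant up to isomorphism. Consequently
\[
|\Bun_r(Q_n)|\simeq\coprod_{E\in\mathscr V_r(Q_n)}B\,|\underline{\Aut}(E)|.
\]
The presheaf $\underline{\Aut}(E)$ is the union of the affine varieties $\{g: g,g^{-1}\in N\}$, where $N$ runs through the finite-dimensional subspaces of $\operatorname{End}(E)$. Restricting a possibly singular variety to smooth test schemes does not change its realization \cite[\S3.5]{Bla}. Hence $|\underline{\Aut}(E)|\simeq\Aut(E)$.

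On the other hand, $\Map(Q_n^{an},BU(r))$ is the disjoint union, over $\mathscr V_r^{top}(Q_n)$, of the classifying spaces of the continuous automorphism groups. Theorem \ref{thm:width}(1) identifies the two decompositions.
\end{proof}

\subsection{Complements}
A single family of examples shows that the three bounds in Theorem \ref{thm:width} are optimal.

\begin{prop}
Let $X_\delta=\mathbf G_m^{\,\delta-1}\times SL_2$, a variety of width $\le\delta$. For $\delta=2,3,4$, it carries a rank $2$ topological bundle that is not algebraizable. For $\delta=3$ this bundle has trivial Chern classes, and for $\delta=4$ it underlies a stably algebraic marked bundle.
\end{prop}
\begin{proof}
The suspension of $X_\delta$ is a wedge of suspensions of spaces $\mathbf G_m^{\wedge a}$ and $S^1\wedge\mathbf G_m^{\wedge a}$. So the Nisnevich cohomology of $X_\delta$ with coefficients in any strictly $\A^1$-invariant sheaf vanishes in degrees $\ge2$. Since $\operatorname{Pic}(X_\delta)=0$ and $BSL_r$ is $\A^1$-simply connected, obstruction theory shows that every algebraic bundle on $X_\delta$ is trivial.

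The space $X_\delta^{an}$ is homotopy equivalent to $(S^1)^{\delta-1}\times S^3$, and the attaching map of its top cell has null suspension. By the Puppe sequence, a nontrivial bundle on $S^{\delta+2}$ stays nontrivial when pulled back along the collapse map. The groups $\pi_{\delta+2}BU(2)=\pi_{\delta+1}S^3$ are $\Z$, $\Z/2$ and $\Z/2$ for $\delta=2,3,4$. Pulling back a generator gives a bundle that is not algebraizable, and its Chern classes vanish if $\delta\ge3$.

Let $\Phi_r$ be the fiber of $BU(r)\to|K_r|$. For $\delta=4$ the generator lifts to $\pi_6\Phi_2$, and the lift defines a marking in which all cycles are zero. The group $\pi_6\Phi_3$ is the kernel of $c_3:\pi_6BU(3)\to\Z$, which is zero. So this marked bundle becomes trivial in rank $3$.
\end{proof}

\end{document}
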